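\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exmpl}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}\newcommand{\PP}{\mathbf P}\newcommand{\Af}{\mathbf A}
\newcommand{\Qbar}{\overline{\Q}}\newcommand{\Sbar}{\overline S}
\newcommand{\cC}{\mathcal C}\newcommand{\cH}{\mathcal H}\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}\newcommand{\cY}{\mathcal Y}
\newcommand{\bP}{\mathbb P}\newcommand{\bV}{\mathbb V}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Tr}{Tr}

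\title[Isogeny estimates independent of the field]{Isogeny and endomorphism estimates\\
independent of the field of definition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the discriminant of the endomorphism ring of an abelian variety over $\Qbar$ is at most exponential in its Faltings height, with a constant depending only on the dimension. The same holds for the least degree of an isogeny between two abelian varieties. The degree of the field of definition does not appear, and the exponential rate is optimal.
\end{abstract}

\maketitle

\section*{Introduction and results}

Isogeny estimates are among the main quantitative tools in the arithmetic of abelian varieties. They make Faltings' finiteness theorems for isogenies~\cite{Fal83} effective, and they supply lower bounds for Galois orbits in problems of unlikely intersections.

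Let $A$ be an abelian variety of dimension $g$ over $\Qbar$, let $h_F(A)$ be its stable Faltings height, and put $h_+(A):=\max\{1,h_F(A)\}$. The \emph{discriminant} of its endomorphism ring is
\[
\Delta(A):=\big|\det\big(\Tr(\varphi_i\varphi_j)\big)_{i,j}\big|,
\]
where $(\varphi_i)_i$ is a basis of $\End(A)$ over $\Z$ and the trace is taken on $H_1(A(\C),\Z)$. If $B$ is isogenous to $A$, we write $\delta(A,B)$ for the least degree of an isogeny $A\to B$. D.~Masser and G.~W\"ustholz \cite{MW93,MW94}, and then \'E.~Gaudron and G.~R\'emond \cite{GR14,GR23}, bounded these two quantities polynomially in the height \emph{and in the degree of a field of definition}.

The problem considered here is to find how fast the height must grow with $\Delta$ or $\delta$ when nothing is known about that degree. Logarithmic growth is known for elliptic curves in two situations. L.~Szpiro and E.~Ullmo~\cite{SU99} established it in the isogeny class of a fixed curve without complex multiplication, with an error term depending on that curve. For curves with complex multiplication it follows from the work of P.~Colmez~\cite{Col98} and of Y.~Nakkajima and Y.~Taguchi~\cite{NT91}, \emph{see}~\cite{Hab15}.

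In higher dimension, Colmez obtained a logarithmic lower bound for complex multiplication by a maximal order, assuming his conjecture on periods and Artin's conjecture. L.~Mocz~\cite{Moc17} showed that the height tends to infinity in an isogeny class with complex multiplication. M.~Kisin and Mocz~\cite{KM} extended this finiteness to isogeny classes satisfying the Mumford--Tate conjecture.

We prove that the growth is at least logarithmic in all cases, uniformly and unconditionally.

\begin{thm}\label{disc}
For each $g\ge1$ there is a constant $c(g)$ such that every abelian variety $A$ of dimension $g$ over $\Qbar$ satisfies
\[
\log\Delta(A)\le c(g)\,h_+(A).
\]
\end{thm}

\begin{thm}\label{isog}
For each $g\ge1$ there is a constant $c(g)$ such that any two isogenous abelian varieties $A,B$ of dimension $g$ over $\Qbar$ satisfy
\[
\log\delta(A,B)\le c(g)\,\max\{h_+(A),h_+(B)\}.
\]
\end{thm}

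In the other direction, Faltings' isogeny lemma gives $|h_F(A)-h_F(B)|\le\frac12\log\delta(A,B)$. Both theorems are optimal up to the value of $c(g)$ (Example~\ref{optimal}), which we have not computed.

\begin{cor}\label{coro}
\emph{(a)} There is an absolute constant $c>0$ such that every point $(j,j')$ of the modular curve $\Phi_N=0$ over $\Qbar$, without complex multiplication, satisfies
$\max\{1,h(j),h(j')\}\ge c\log N$.

\emph{(b)} For $H\ge1$, an isogeny class of abelian varieties of dimension $g$ over $\Qbar$ contains at most $e^{c(g)H}$ isomorphism classes of height at most $H$.
\end{cor}

These results come from the following principle: as far as endomorphisms are concerned, the degree of the field may be assumed to be at most exponential in the height.

\begin{thm}\label{companion}
Let $A$ be a principally polarized abelian variety of dimension $g$ over $\Qbar$. There is a principally polarized abelian variety $A'$ over a number field $K'$ with
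\[
\max\{[K':\Q],\,h_+(A')\}\le e^{c(g)h_+(A)},
\]
and an isomorphism $H_1(A(\C),\Z)\to H_1(A'(\C),\Z)$ carrying $\End(A)$ onto $\End(A'_{\Qbar})$.
\end{thm}

Let us describe the proof. The variety $A$ and the de Rham matrices of its endomorphisms define a point $z$ of a fixed vector bundle. For each prime $p$ these matrices preserve the conjugate filtration modulo $p$. This is a congruence of degree $O(p)$ in the moduli of $A$, but only of degree one in the matrices, whose height is unknown (\S~\ref{congruences}).

Given a subvariety $Y$ through $z$, there are two possibilities. If the congruences are nontrivial on $Y$, they yield an auxiliary polynomial which cuts $Y$ down (\S~\ref{auxiliary}). The gain is a sum $\sum(\log p)/p$, as in the work of E.~Bombieri and U.~Zannier~\cite{BZ01} and in P.~Salberger's global determinant method~\cite{Sal23}. If on the contrary the congruences for one suitable prime hold identically on a component of the reduction of $Y$, the endomorphisms of $A$ persist along $Y$ (\S~\ref{persistence}). We then specialize to a point of small degree without acquiring new endomorphisms (\S~\ref{specialization}), and apply the classical estimates there (\S~\ref{proofs}). Each step increases degrees and heights only polynomially, and this is what gives the optimal rate.

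The standard results we use are recalled in \S~\ref{generalities}. Sections~\ref{auxiliary} to~\ref{specialization} rely on the notation of \S~\ref{congruences} and \S~\ref{charts}, and can be read independently of one another.

\setcounter{tocdepth}{1}
\tableofcontents
\renewcommand{\thesection}{\Roman{section}}

\section{Generalities on heights and Hilbert functions}\label{generalities}

We fix $g$ and an embedding $\Qbar\subset\C$. The letter $c$ denotes a positive constant depending only on $g$, whose value may change from one occurrence to the next. We write $h$ for the absolute logarithmic Weil height, and normalize $|p|_w=p^{-1}$ for $w\mid p$. Endomorphisms are always taken over an algebraic closure. Those of an abelian variety over a number field are defined over an extension of degree at most $c$~\cite{Sil92}. The Faltings height is additive on products, invariant under duality and bounded below in terms of the dimension \cite{Fal83,Ray85}.

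By a \emph{variety} we mean an integral closed subscheme $Y\subset\PP^M_\Q$, where $M$ will depend only on $g$. It need not be geometrically irreducible. We denote by $\cY$ its closure in $\PP^M_\Z$, by $\cY_p$ the fibre of $\cY$ over $\F_p$, and by $h(Y)\ge0$ the height of $\cY$ for the Fubini--Study metric~\cite{BGS94}. For a variety $Y$ and a nonzero polynomial $f$ with integer coefficients we put
\[
\kappa(Y):=2+\deg(Y)+h(Y),\qquad \kappa(f):=2+\deg(f)+\log\|f\|_1 .
\]

\begin{lem}\label{bezout}
Let $Y$ be a variety of dimension $d\ge1$, and $f$ a form with integer coefficients which does not vanish on $Y$.

\emph{(a)} Every component $Y'$ of $Y\cap\{f=0\}$ satisfies $\kappa(Y')\le c\,\kappa(Y)\kappa(f)$.

\emph{(b)} There are at most $c\,\kappa(Y)\kappa(f)$ primes $p$ such that $f$ vanishes on a component of $\cY_p$.

\emph{(c)} Let $t_1,\dots,t_M$ be the coordinates of a standard affine chart meeting $Y$, with $t_1,\dots,t_d$ algebraically independent on $Y$. For $j>d$, the irreducible polynomial $P_j\in\Z[t_1,\dots,t_d,t_j]$ vanishing on $Y$ satisfies $\kappa(P_j)\le c\,\kappa(Y)$.
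\end{lem}

\begin{proof}
The divisor of $f$ on $\cY$ is effective, of height at most $\deg(f)h(Y)+\deg(Y)\log\|f\|_1$. Its horizontal components have nonnegative height, and a component above $p$ has height at least $\log p$ \cite[\S~3.2]{BGS94}. With B\'ezout's theorem this gives (a) and (b). Part (c) combines the bound for the height of a coordinate projection with the comparison between the height of a hypersurface and that of its equation, \emph{see} \cite[\S\S~1.2 and 2.2]{KPS01}.
\end{proof}

Let $Z$ be a reduced equidimensional projective scheme over a perfect field, of dimension $d$ and degree $\mu$. Its Hilbert function satisfies
\begin{equation}\label{hilbert}
\mu\binom{m-\mu+d}{d}\le H_Z(m)\le\mu\binom{m+d}{d}\qquad\text{for } m\ge\mu,
\end{equation}
whatever the dimension of the ambient space. The upper bound is due to M.~Chardin~\cite{Cha89}. The lower bound follows by projecting $Z$ birationally onto a hypersurface of $\PP^{d+1}$ over the algebraic closure, \emph{see} also~\cite{Som97}.

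Finally, here are the classical estimates in the form in which we use them.

\begin{thm}\label{classical}
Let $A$ be an abelian variety of dimension $g$ over a number field $K$, and put $T:=\max\{2,[K:\Q],h_F(A)\}$.

\emph{(a) (\cite{MW94}, see also \cite{Mas96,GR23})} If $A$ is principally polarized, then $\Delta(A)\le T^{c}$.

\emph{(b) (\cite[Thm.~1.4]{GR14})} If $B$ is isogenous to $A$ over $K$, then $\delta(A,B)\le T^{c}$.
\end{thm}

\section{Endomorphisms and congruences}\label{congruences}

The moduli stack of principally polarized abelian varieties of dimension $g$ has a proper toroidal compactification over $\Z$. Its boundary is a Cartier divisor, and it carries a semi-abelian scheme extending the universal family \cite[Thm.~IV.5.7]{FC90}. By Chow's lemma \cite[Thm.~4.12]{DM69}, there is an integral projective scheme $\Sbar\subset\PP^n_\Z$, flat over $\Z$, mapping onto this compactification. We fix one. Let $G\to\Sbar$ be the induced semi-abelian scheme, $D$ the inverse image of the boundary, and $S:=\Sbar\setminus D$. For a point $x$ of $S$, or of a scheme over $S$, we write $A_x$ for the corresponding abelian variety.

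We have
\begin{equation}\label{upper}
h_+(A_x)\le c\,(1+h(x))\qquad\text{for all } x\in S(\Qbar),
\end{equation}
and every principally polarized $A$ over $\Qbar$ is isomorphic to some $A_x$ with
\begin{equation}\label{lower}
h(x)\le c\,h_+(A).
\end{equation}
Indeed, $h_+$ is comparable to $1+h$ on the coarse moduli space~\cite[\S~3]{Fal83}. For a surjective morphism $f$ of quasi-projective varieties one has $1+h(f(x))\ll 1+h(x)$. Moreover every point has a preimage satisfying the reverse inequality, as one sees by taking multisections and using noetherian induction.

Over $S$, the abelian scheme $G$ has a universal vector extension. Using the polarization, we identify its vector part with the bundle $\omega_G$ of invariant differentials. We need to extend it over the boundary.

\begin{lem}\label{extension}
For some $k\ge0$ there is a commutative extension $0\to\cW\to E\to G\to0$ over $\Sbar$, with $\cW=\omega_G(kD)$, which restricts to the universal vector extension over $S$.

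Let $R$ be a discrete valuation ring with fraction field $K$, and let $x\in\Sbar(R)$ have its generic point in $S$. Every $K$-endomorphism $\varphi$ of $G_{x,K}$ extends to an endomorphism of the sequence $0\to\cW_x\to E_x\to G_x\to0$ over $R$.
\end{lem}

\begin{proof}
The direct image of $\omega_G|_S$ on $\Sbar$ is the direct limit of the $\omega_G(kD)$. Hence the torsor underlying the universal extension extends to a torsor under $\omega_G(kD)$ on $G$, for large $k$. Its group law is a trivialization of a torsor on $G\times_{\Sbar}G$, and this extends after increasing $k$. The group axioms then hold by density.

The endomorphism $\varphi$ and its Rosati adjoint $\varphi^\dagger$ extend to $G_x$ \cite[Prop.~I.2.7]{FC90}. The endomorphism $\psi$ induced by $\varphi$ on $\cW_{x,K}$ is the pull-back by $\varphi^\dagger$, so it preserves $\cW_x$. The lift of $\varphi$ to $E_{x,K}$ is a splitting $\sigma$ over $K$ of the extension $\varphi^*E_x-\psi_*E_x$, and we must show that $\sigma$ is integral.

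In local trivializations of the underlying torsor, $\sigma$ is given by functions $\sigma_i$ with values in $\cW_{x,K}$, whose differences are integral. Let $\pi$ be a uniformizer, and suppose that they have a pole of order $e\ge1$ along the special fibre. The reductions of the $\pi^e\sigma_i$ then glue to a nonzero homomorphism from the special fibre of $G_x$ to a vector group. This is impossible for a semi-abelian variety.
\end{proof}

Put $\cH:=\Lie(E)$ and $\cT:=\Lie(G)=\cH/\cW$. Over $S$, the bundle $\cH$ is the first de Rham cohomology of the dual abelian scheme, and $\cW$ is its Hodge filtration \cite[Ch.~I, \S~4]{MM74}. It carries the Gauss--Manin connection $\nabla$, pulled back from the moduli stack. For $x\in S(\C)$ we have $\End(\cH_x)=\End H_1(A_x,\C)$, and an element of $\End H_1(A_x,\Z)$ belongs to $\End(A_x)$ if and only if it preserves $\cW_x$.

Let $p$ be a prime. The $p$-th power operation on the Lie algebra of $E_{\F_p}$ vanishes on $\cW$, so it defines a linear map
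\[
F_p\colon \cT^{(p)}\longrightarrow\cH\qquad\text{over }\Sbar_{\F_p},
\]
where $\cT^{(p)}$ is the pull-back of $\cT$ by the absolute Frobenius. Over $S_{\F_p}$ this is the Frobenius of de Rham cohomology. There it is an isomorphism onto a horizontal subbundle $\cC\subset\cH$, the \emph{conjugate filtration} \cite[\S~2]{Kat72}.

Put $r:=4g^2$ and $\cV:=\End(\cH)^{r}$. Let $\bP$ be the bundle of lines in $\cO\oplus\cV$. It contains the total space of $\cV$ as an open subset, and we write $\bV$ for the part of this total space lying above $S$. On $\bV$ the bundle $\End(\cH)$ has tautological sections $u_1,\dots,u_r$. We fix an embedding of $\cO\oplus\cV$ as a subbundle of some $\cO(b)^{n'+1}$. This gives closed immersions
\[
\bP\subset\PP^n_\Z\times\PP^{n'}_\Z\subset\PP^M_\Z,
\]
the second one being the Segre embedding. If $x\in S(\Qbar)$ and $\varphi_1,\dots,\varphi_r\in\End(A_x)$, their action on $\cH_x$ defines a point
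\[
z=(x,\xi)\in\bV(\Qbar)\subset\PP^n(\Qbar)\times\PP^{n'}(\Qbar).
\]
We say that such a point \emph{comes from endomorphisms}.

\begin{prop}\label{sigma}
There are a positive integer $c_0=c_0(g)$ and, for each prime $p$, a finite set $\Sigma_p$ of forms of bidegree $(c_0p,1)$ with integer coefficients, with the following properties.

\emph{(a)} A point of $\bV(\overline{\F}_p)$ is a common zero of $\Sigma_p$ if and only if $u_1,\dots,u_r$ preserve $\cC$ at that point.

\emph{(b)} If $z=(x,\xi)$ comes from endomorphisms, then for all $s\in\Sigma_p$ and all $w\mid p$
\[
|s(x,\xi)|_w\le p^{-1}\,\|x\|_w^{c_0p}\,\|\xi\|_w .
\]
\end{prop}

\begin{proof}
Consider the map of bundles on $\Sbar_{\F_p}$
\begin{align*}
\theta\colon\End(\cH)\otimes(\det\cT\otimes\cT)^{(p)}&\longrightarrow\textstyle\bigwedge^{g+1}\cH,\\
u\otimes(v_1\wedge\dots\wedge v_g)\otimes v&\longmapsto F_pv_1\wedge\dots\wedge F_pv_g\wedge uF_pv .
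\end{align*}
Fix $b'$ and global generators $\beta_i$ of $(\det\cT\otimes\cT)(b')$ and $\lambda_j$ of $(\bigwedge^{g+1}\cH)^\vee(b')$ over $\Sbar$. The expressions $\lambda_j\theta(u_l\otimes\beta_i^{(p)})$ are linear forms on $\cV$ with values in $\cO(b'(p+1))$. We extend them by zero on the summand $\cO$. We then multiply them by all the monomials on $\PP^n$ of the appropriate degree, so that they take values in $\cO(b+c_0p)$.

By Serre's vanishing theorem on $\PP^n_\Z$, they lift to forms of bidegree $(c_0p,1)$ with integer coefficients once $c_0$ is large enough, independently of $p$. Let $\Sigma_p$ consist of one lift of each. Part (a) is clear.

For (b), let $R$ be the valuation ring of $w$ in a field of definition of $x$ and the $\varphi_l$. The point $x$ extends to $\Sbar(R)$, and by Lemma~\ref{extension} the point $z$ extends to an $R$-point of the total space of $\cV$. Over $R/pR$ each $\varphi_l$ commutes with the $p$-th power operation, and so it preserves the image of $F_p$. This image has $g$ generators, whence $\theta(\varphi_l\otimes\cdot)=0$. Thus $\Sigma_p$ vanishes at $z$ modulo $pR$.
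\end{proof}

Note that (b) holds whatever the ramification of $w$ and the reduction type of $A_x$.

\begin{lem}\label{point}
Let $A$ be a principally polarized abelian variety of dimension $g$ over $\Qbar$, and put
\[
\Theta:=e^{h_+(A)}+\log\Delta(A).
\]
There is a point $z=(x,\xi)$, coming from endomorphisms $\varphi_1,\dots,\varphi_r$ which generate the group $\End(A_x)$, such that $A_x\cong A$, $h(x)\le c\log\Theta$ and $h(\xi)\le c\,\Theta$.
\end{lem}

\begin{proof}
Choose $x$ as in~\eqref{lower}. The Rosati form $\|\varphi\|^2=\Tr(\varphi\varphi^\dagger)$ on $\End(A)$ is integral and positive definite. Its discriminant is $\Delta(A)$, because $\dagger$ is an automorphism of this lattice. The rank is at most $r$, so Minkowski's second theorem gives generators with $\|\varphi_l\|\le c\,\Delta(A)^{1/2}$.

By Lemma~\ref{extension} they act integrally on $\cH_x$ at every finite place. At an archimedean place, $\|\varphi_l\|$ is the norm of $\varphi_l$ for the Hodge metric. This metric has moderate growth~\cite{Sch73}: it differs from a fixed continuous metric on $\cH$ over $\Sbar(\C)$ by a factor at most $c\,\|1_D\|^{-c}$, where $1_D$ is the canonical section of $\cO(D)$. The average of $-\log\|1_D(x)\|$ over the archimedean places is at most $c\,(1+h(x))$. Summing over all places gives $h(\xi)\le\frac12\log\Delta(A)+c\,(1+h(x))$.
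\end{proof}

\emph{Until the end of \S~\ref{specialization} we fix $A$, $\Theta$ and $z$ as in this lemma.}

\section{Charts and good primes of a subvariety}\label{charts}

Let $Y\subset\bP_\Q$ be a variety of dimension $d\ge1$ containing $z$. We construct an open subset of $\cY$ on which differential calculus behaves as it does at the generic point.

\begin{lem}\label{chart}
There is a form $f_Y$ with integer coefficients, not vanishing on $Y$ and with $\kappa(f_Y)\le c\,\kappa(Y)$, such that $U:=\cY\cap\{f_Y\ne0\}$ has the following properties.

\emph{(a)} $U$ is contained in $\bV$ and in a standard affine chart of $\PP^M_\Z$, and $d$ of the affine coordinates define an \'etale morphism $t=(t_1,\dots,t_d)\colon U\to\Af^d_\Z$.

\emph{(b)} On $U$ there are linear forms $\nu_1,\dots,\nu_{g^2}$ on $\End(\cH)$ whose common kernel is the subbundle of endomorphisms preserving $\cW$.

\emph{(c)} Write $\nabla^\alpha:=\prod_i\nabla_{\partial/\partial t_i}^{\alpha_i}$ for a multi-index $\alpha$. The $\nabla^\alpha u_l$ generate a subbundle $\cM$ of $\End(\cH)$ on $U$, and the $\nabla^\alpha\nu_l$ generate a subbundle $\cN$ of $\End(\cH)^\vee$. Each of them has a basis consisting of such derivatives with $|\alpha|<r$.
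\end{lem}

Here a subbundle is locally a direct summand. By construction $\cM$ and $\cN$ are horizontal.

\begin{proof}
Cover $\bV$, once and for all, by finitely many open subsets of $\bP$ of the form $\{q\ne0\}$ inside a standard affine chart, on each of which $\cH$ has a basis extending a basis of $\cW$. On each of them, fix expressions in $\Z[t_1,\dots,t_M,1/q]$ for the matrices of the $u_l$ and for the coefficients of $dt_1,\dots,dt_M$ in the matrix of $\nabla$. Let the $\nu_l$ be the entries of the block $\cW\to\cH/\cW$. Choose one of these open sets containing $z$.

Order the coordinates and define $P_j$ as in Lemma~\ref{bezout}(c). Put $J:=\prod_{j>d}\partial P_j/\partial t_j$, which does not vanish on $Y$. The scheme $\{P_{d+1}=\dots=P_M=0,\ J\ne0\}$ is \'etale over $\Af^d_\Z$. It is therefore regular, and its irreducible components are open. One of them is $\cY\cap\{J\neq0\}$, which is thus \'etale over $\Af^d_\Z$.

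On this scheme $\partial t_j/\partial t_i=-(\partial P_j/\partial t_i)/(\partial P_j/\partial t_j)$ for $i\le d<j$. Hence, for $|\alpha|<r$, the coordinates of $\nabla^\alpha u_l$ and $\nabla^\alpha\nu_l$ are zero or of the form $Q/(qJ)^k$ with $k\le c$ and $\kappa(Q)\le c\,\kappa(Y)$.

Over the function field $\Q(Y)$, the spans of the $\nabla^\alpha u_l$ with $|\alpha|\le k$ form an increasing sequence of nonzero subspaces of a space of dimension $r$. The sequence is stationary as soon as two consecutive terms agree, hence from $k=r-1$ on. Choose a basis of the last term among the $\nabla^\alpha u_l$ with $|\alpha|<r$, and let $f_1$ be the numerator of a nonzero maximal minor of this basis. Define $f_2$ in the same way from the $\nu_l$.

Let $f_Y$ be the homogenization of $qJf_1f_2$, multiplied by the coordinate which defines the affine chart. On $U$ the chosen derivatives span subbundles. These contain all the other derivatives at the generic point, hence everywhere since $U$ is integral.
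\end{proof}

We say that a prime $p$ is \emph{good for $Y$} if $U$ meets every component of $\cY_p$. In this case $\cY_p$ is generically reduced. By Lemma~\ref{bezout}(b), all but at most $c\,\kappa(Y)^2$ primes are good for $Y$.

\section{An auxiliary polynomial}\label{auxiliary}

\begin{prop}\label{cut}
There is a constant $c_1=c_1(g)$ with the following property. Let $Y\subset\bP_\Q$ be a variety of dimension $d\ge1$ containing $z$, and let $a\ge(\Theta\,\kappa(Y))^{c_1}$ be an integer. Suppose that, for every good prime $p$ with $a<p\le a^2$, no component of $\cY_p$ lies in the zero set of $\Sigma_p$. Then $z$ lies on a variety $Y'\subsetneq Y$ with $\kappa(Y')\le a^{c}$.
\end{prop}

\begin{proof}
Let $\mathcal P$ be the set of good primes in $(a,a^2]$. If $c_1$ is large enough, then $\deg(Y)\le a$, $h(\xi)\le a$, and at most $a/4$ primes are not good. Mertens' estimate gives
\begin{equation}\label{mertens}
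\sum_{p\in\mathcal P}\frac{\log p}{p}\ge\log a-4-\frac a4\cdot\frac{\log a}{a}\ge\frac12\log a .
\end{equation}

Embed $\cY$ by the monomials of bidegree $(a,1)$, and let $\mu\le a^d\deg(Y)$ be its degree in this embedding. Let $R_m$ be the group of integral forms of bidegree $(am,m)$, modulo those vanishing on $Y$. It is free and generated by monomials. We take
\[
m:=32\,d\,c_0\,a\,\mu,\qquad H:=\operatorname{rank}R_m\le\mu\binom{m+d}{d}.
\]

For $p\in\mathcal P$ put $e_p:=\lceil c_0p/a\rceil\le2c_0p/a$. Consider the forms of bidegree $(ae_p,e_p)$ in the ideal generated by $\Sigma_p$. By hypothesis, those vanishing on a given component of $\cY_p$ form a proper subspace modulo $p$. There are at most $\deg(Y)<p$ components, and a vector space over $\F_p$ is not the union of fewer than $p$ proper subspaces. Hence one of these forms, say $s_p$, vanishes on no component of $\cY_p$. Put
\[
j_p:=\Big\lfloor\frac{m}{8de_p}\Big\rfloor\ge\frac{m\,a}{32\,d\,c_0\,p},
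\qquad
L_p:=p^{j_p}R_m+s_p^{j_p}R_{m-j_pe_p}\subset R_m .
\]

We bound the index of $L_p$. Since $p$ is good, the reduced scheme $Z$ underlying $\cY_p$ is equidimensional of dimension $d$ and of degree $\mu$. The form $s_p$ is not a zero divisor in its homogeneous coordinate ring. The image of $L_p$ in $R_m/pR_m$ therefore has dimension at least $H_Z(m-j_pe_p)$. We have $m-j_pe_p-\mu\ge(1-\frac1{4d})m$, so~\eqref{hilbert} gives
\[
H_Z(m-j_pe_p)\ge\Big(1-\frac1{4d}\Big)^d\mu\binom{m+d}{d}\ge\frac34H .
\]
Thus $R_m/L_p$ is killed by $p^{j_p}$ and has at most $H/4$ generators. With $\Pi:=\prod_{p\in\mathcal P}p^{j_p}$, the subgroup $L:=\bigcap_pL_p$ has index at most $\Pi^{H/4}$ in $R_m$.

Choose $H$ monomials which are linearly independent in $R_m$. They have more than $\Pi^{H/4}$ combinations with integer coefficients in $[0,\Pi^{1/4}]$. The difference of two of these is a form $f$, nonzero on $Y$, whose class lies in $L$ and which satisfies $\|f\|_1\le H\,\Pi^{1/4}$.

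By Proposition~\ref{sigma}(b), for all $p\in\mathcal P$ and $w\mid p$ we have
\[
|f(x,\xi)|_w\le p^{-j_p}\|x\|_w^{am}\|\xi\|_w^m .
\]
Suppose that $f(z)\ne0$. The product formula gives
\[
\tfrac34\log\Pi\le\log H+am\,h(x)+m\,h(\xi)\le c\,am\log\Theta,
\]
because $\log H\le(d+1)m$, $h(x)\le c\log\Theta$ and $h(\xi)\le a$. On the other hand, \eqref{mertens} gives $\log\Pi\ge am\log a/(64\,dc_0)$. For $c_1$ large enough this is a contradiction. Hence $f(z)=0$.

Multiply $f$ by the $(a-1)m$-th power of a coordinate of $\PP^{n'}$ which does not vanish at $\xi$. We obtain a form of degree $am$ on $\PP^M$ which vanishes at $z$ but not on $Y$. Both $m$ and $\log\Pi$ are at most $a^c$, so Lemma~\ref{bezout}(a) applies to a component $Y'$ through $z$ and gives the result.
\end{proof}

\section{Persistence of the endomorphisms}\label{persistence}

We now treat the case excluded in Proposition~\ref{cut}. Let $Y\subset\bP_\Q$ again be a variety of positive dimension containing $z$. Choose an irreducible component $Y_1$ of $(Y\cap\bV)_\C$ through $z$, a resolution $\widetilde Y\to Y_1$ which is an isomorphism above the smooth locus, and a point $\tilde z$ above $z$. We view $U(\C)\cap Y_1$ as a dense Zariski open subset of $\widetilde Y$. Since $Y$ is irreducible over $\Q$, every point of $U(\Qbar)$ has a Galois conjugate in $Y_1$.

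We use the following theorem of P.~Deligne~\cite{Del82}, D.~Blasius and J.-P.~Wintenberger~\cite{Bla94}. A Hodge tensor on an abelian variety over a number field is absolutely Hodge, and its $p$-adic and de Rham components correspond under the $p$-adic comparison isomorphism. In particular, if the tensor is defined over the ground field, its de Rham component is fixed by the crystalline Frobenius at every unramified place of good reduction.

\begin{prop}\label{persist}
Suppose that, for some good prime $p>2$, a component $Z$ of $\cY_p$ lies in the zero set of $\Sigma_p$. Then parallel transport along any path in $\widetilde Y$ from $\tilde z$ to a point $y$ maps $\End(A)$ into $\End(A_y)$.
\end{prop}

\begin{proof}
The set $Z\cap U$ is a nonempty open subset of the smooth scheme $U_{\F_p}$. On it the $u_l$ preserve $\cC$, by Proposition~\ref{sigma}(a). As $\cC$ is horizontal, so do all the $\nabla^\alpha u_l$. Hence
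\begin{equation}\label{stable}
\cM\cdot\cC\subset\cC\qquad\text{on } Z\cap U .
\end{equation}

We next find a variation of Hodge structure inside $\cM$. Let $\Gamma$ be the identity component of the algebraic monodromy group of the family on $\widetilde Y$, based at $\tilde z$. Let $V_{\tilde z}$ be the smallest $\Gamma$-stable subspace of $\End H_1(A,\Q)$ containing $\End(A)$. The group $\Gamma$ is normal in the generic Mumford--Tate group~\cite[Thm.~1]{And92}. It is therefore normalized by the Mumford--Tate group of $A$, which fixes $\End(A)$. Thus $V_{\tilde z}$ is a Hodge substructure.

On a connected finite \'etale cover of $\widetilde Y$, this subspace defines a local system $V$ with trivial determinant. The theorem of the fixed part~\cite[\S~4.1]{Del71}, applied to that determinant, shows that $V$ is a subvariation of Hodge structure. Its Hodge numbers are constant. It is enough to prove that $V$ is of type $(0,0)$ at one point.

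The fundamental group of $U(\C)\cap Y_1$ maps onto that of $\widetilde Y$. Hence $\cM$ extends to a horizontal subbundle on $\widetilde Y$, which contains the $u_l$ by continuity. Its fibre at $\tilde z$ contains $\varphi_1,\dots,\varphi_r$ and is stable under monodromy. Therefore $V\subset\cM$.

Choose a closed point of $Z\cap U$, and lift its coordinates $t_1,\dots,t_d$ to zero or to roots of unity of order prime to $p$. Since $t$ is \'etale, we obtain a point $y\in U(K)$, with $K$ a number field, which reduces to the chosen point at an unramified place $w\mid p$. After a conjugation we may assume that $y\in Y_1$. Let $V_y\subset\cM_y$ be the fibre of $V$ at a point above $y$.

The orthogonal projector onto $V_y$ is a Hodge tensor on $A_y$. The Galois group acts on absolute Hodge tensors of this type through a finite quotient. The inertia at $w$ acts trivially, as one sees on the $\ell$-adic components, because $A_y$ has good reduction. After an extension of $K$ unramified at $w$, the projector is thus defined over $K$. By the theorem recalled above, its image is a subspace
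\[
V_{\rm dR}\subset\cM_y\otimes K_w\subset\End(\cH_y)\otimes K_w
\]
stable under conjugation by the crystalline Frobenius $F$. From now on $\cH_y$, $\cW_y$ and $\cM_y$ denote the fibres over the ring of integers of $K_w$.

Write $\cH_y=T\oplus\cW_y$. There is a semilinear automorphism $\Psi$ of $\cH_y$ such that $F=\Psi$ on $T$ and $F=p\Psi$ on $\cW_y$. The conjugate filtration is the reduction of $\Psi(T)$.

Suppose that $V_y$ is not of type $(0,0)$. By Hodge symmetry it has a nonzero part of type $(1,-1)$. So $V_{\rm dR}$ contains an element $v\ne0$ which kills $\cW_y$ and maps $T$ into $\cW_y\otimes K_w$. We scale it to be integral and nonzero modulo $p$. Then
\[
v':=p^{-1}FvF^{-1}=\Psi v\Psi^{-1}
\]
is integral and lies in $V_{\rm dR}$. It lies in $\cM_y$, because $\cM_y$ is a direct summand of $\End(\cH_y)$. But $v'$ maps $\Psi(T)$ into its complement $\Psi(\cW_y)$, by a map which is nonzero modulo $p$. This contradicts~\eqref{stable}.
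\end{proof}

\section{Specialization without new endomorphisms}\label{specialization}

Masser~\cite{Mas96} proved that, in a fixed family, most specializations preserve the endomorphism ring. We need one such specialization, with a polynomial dependence on the family. Like D.~Maulik and B.~Poonen~\cite{MP12}, we find it in a $p$-adic residue disc. We keep the notation $Y_1$ and $\widetilde Y$ from the beginning of \S~\ref{persistence}.

\begin{prop}\label{special}
Let $Y\subset\bP_\Q$ be a variety of dimension $d\ge1$ containing $z$. There is a point $y\in U(\Qbar)\cap Y_1$, of degree and height at most $\kappa(Y)^c$, such that parallel transport along any path in $\widetilde Y$ from $y$ to a point $y'$ maps $\End(A_y)$ into $\End(A_{y'})$.
\end{prop}

\begin{proof}
Write $\kappa:=\kappa(Y)$. It suffices to find $y\in U(\Qbar)$, of degree and height at most $\kappa^c$, such that
\begin{equation}\label{kill}
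\cN_y\text{ annihilates }\End(A_y).
\end{equation}
Indeed, this condition is invariant under Galois conjugation, so we may assume that $y\in Y_1$. The annihilator of $\cN$ is horizontal and preserves $\cW$. The transport of an endomorphism of $A_y$ thus preserves $\cW$ near $y$, and then along every path by analytic continuation.

The projection $t$ of the affine part of $Y$ is finite and surjective above the locus where no leading coefficient of a $P_j$ vanishes. The image of $\{f_Y=0\}$ lies in a hypersurface of degree at most $\kappa^c$. Choose $\tau\in\Z^d$ outside these two exceptional sets, with coordinates between $0$ and $\kappa^c$, and choose $y_0\in U(\Qbar)$ above $\tau$. By Lemma~\ref{bezout}(c), its degree and height are at most $\kappa^c$.

The affine coordinates of $y_0$ and the inverse of $f_Y(y_0)$ have degree and height at most $\kappa^c$. They are therefore integral above all but $\kappa^c$ primes. Put $e:=r^{d+3}$. There is a prime $p$ with $2e<p\le\kappa^c$ at which $y_0$ is an integral point of $U$. Fix an embedding $\Qbar\subset\C_p$, and let $O$ be the ring of Witt vectors of $\overline{\F}_p$. Since $t$ is \'etale, $y_0\in U(O)$.

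Let $\pi$ be a root of $\pi^e=p$. Let $y$ be the point of $U(O[\pi])$ with the same reduction as $y_0$ and with
\[
t_i(y)=\tau_i+\pi^{k_i},\qquad k_i:=r^{d+1}+r^{i-1}\qquad(1\le i\le d).
\]
It is algebraic, of degree and height at most $\kappa^c$, again by Lemma~\ref{bezout}(c). We show that it satisfies~\eqref{kill}.

Let $\psi\in\End(A_y)$. By good reduction it is defined over $O[\pi]$. Its reduction acts on crystalline cohomology and gives an element $\psi_0$ of $\End(\cH_{y_0})$, defined over $O$. As $e<p-1$, the ideal $(\pi)$ has topologically nilpotent divided powers. By the functoriality of the comparison between crystalline and de Rham cohomology~\cite[\S~2]{BO83}, the action of $\psi$ on $\cH_y$ is the parallel transport of $\psi_0$. Since $\psi$ preserves $\cW_y$, Taylor's formula gives
\begin{equation}\label{taylor}
0=\langle\nu_l(y),\psi\rangle=\sum_\alpha\frac{a_{l,\alpha}}{\alpha!}\,\pi^{k\cdot\alpha},
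\qquad a_{l,\alpha}:=\langle(\nabla^\alpha\nu_l)(y_0),\psi_0\rangle,
\end{equation}
for every $l$.

Suppose that $\cN_{y_0}$ does not annihilate $\psi_0$. By Lemma~\ref{chart}(c), after dividing $\psi_0$ by a power of $p$ we may assume that all the $a_{l,\alpha}$ lie in $O$, and that $a_{l,\alpha}$ is a unit for some $l$ and some $\alpha$ with $|\alpha|<r$. Fix this $l$, and normalize the valuation by $v(p)=1$.

For $|\alpha|<r$, the integers $k\cdot\alpha=|\alpha|\,r^{d+1}+\sum_i\alpha_ir^{i-1}$ are pairwise distinct and less than $r^{d+2}$. The terms of~\eqref{taylor} with $|\alpha|<r$ and $a_{l,\alpha}$ a unit therefore have distinct valuations, all less than $1/r$. Every other term has valuation at least $1/r$:
\begin{itemize}
\item if $|\alpha|<r$ and $a_{l,\alpha}$ is not a unit, its valuation is at least $1$;
\item if $r\le|\alpha|<p$, it is at least $|\alpha|/r^2\ge1/r$;
\item if $|\alpha|\ge p$, it is at least $|\alpha|\big(\frac1{r^2}-\frac1{p-1}\big)\ge1$.
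\end{itemize}
The sum is thus nonzero, a contradiction. Hence $\cN_{y_0}$ annihilates $\psi_0$. As $\cN$ is horizontal, $\cN_y$ annihilates $\psi$.
\end{proof}

\section{Proof and optimality of the estimates}\label{proofs}

We first prove Theorem~\ref{companion} with $\Theta$ in place of $e^{h_+(A)}$.

\begin{prop}\label{weak}
Let $A$ be a principally polarized abelian variety of dimension $g$ over $\Qbar$, and $\Theta=e^{h_+(A)}+\log\Delta(A)$. There are a principally polarized abelian variety $A'$ over a number field $K'$, with $[K':\Q]\le\Theta^c$ and $h_+(A')\le\Theta^c$, and an isomorphism $H_1(A(\C),\Z)\to H_1(A'(\C),\Z)$ carrying $\End(A)$ onto $\End(A')$.
\end{prop}

\begin{proof}
Take $z$ as in Lemma~\ref{point}, and start with $Y=\bP_\Q$. As long as $Y$ has positive dimension and satisfies the hypothesis of Proposition~\ref{cut} for $a=\lceil(\Theta\,\kappa(Y))^{c_1}\rceil$, replace it by $Y'$. There are at most $\dim\bP_\Q$ steps. We end with a variety $Y$ containing $z$ and such that $\kappa(Y)\le\Theta^c$.

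If $Y$ has dimension zero, then $[\Q(x):\Q]\le\deg(Y)$ and we take $A'=A_x$. Otherwise Proposition~\ref{persist} applies to $Y$. Take $y$ as in Proposition~\ref{special} and put $A':=A_y$, whose height is bounded by~\eqref{upper}. Parallel transport along a path from $\tilde z$ to $y$ maps $\End(A)$ into $\End(A')$ by Proposition~\ref{persist}. Its inverse maps $\End(A')$ into $\End(A)$ by Proposition~\ref{special}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{disc} and~\ref{companion}]
Suppose first that $A$ is principally polarized. By Proposition~\ref{weak} and Theorem~\ref{classical}(a), we have $\Delta(A)=\Delta(A')\le\Theta^c$. Hence
\[
\log\Delta(A)\le c\,h_+(A)+c\log\big(1+\log\Delta(A)\big),
\]
which implies $\log\Delta(A)\le c\,h_+(A)$. In particular $\Theta\le e^{c\,h_+(A)}$, and Proposition~\ref{weak} becomes Theorem~\ref{companion}.

In general, $X:=(A\times A^\vee)^4$ is principally polarized by Zarhin's trick, and $h_F(X)=8h_F(A)$. Let $\varepsilon\in\End(X)$ be the projector onto one factor $A$. The group $\End(X)$ is the direct sum of $\varepsilon\End(X)\varepsilon=\End(A)$ and of the kernel of $\varphi\mapsto\varepsilon\varphi\varepsilon$. These summands are orthogonal for the trace form, which is integral. Thus $\Delta(A)$ divides $\Delta(X)$, and Theorem~\ref{disc} follows from the case of $X$.
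\end{proof}

\begin{proof}[Proof of Theorem~\ref{isog}]
Put $H:=\max\{h_+(A),h_+(B)\}$, and apply Theorem~\ref{companion} to $X:=(A\times B\times A^\vee\times B^\vee)^4$. We obtain $X'$ over a field $K'$, with degree and height at most $e^{cH}$. After an extension of bounded degree, all the endomorphisms of $X'$ are defined over $K'$.

The projectors $\varepsilon_A,\varepsilon_B$ of $X$ onto factors $A$ and $B$ correspond to idempotents of $\End(X')$. Their images are direct factors $A'$ and $B'$ of $X'$. Since $\Hom(A,B)=\varepsilon_B\End(X)\varepsilon_A$, we get a bijection $\Hom(A,B)\to\Hom(A',B')$ compatible with the action on integral homology. It preserves isogenies and their degrees, so $\delta(A,B)=\delta(A',B')$.

The Faltings height is additive and bounded below, whence $h_F(A')\le h_F(X')+c$. Theorem~\ref{classical}(b) now gives $\delta(A',B')\le e^{cH}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro}]
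In (a), the curves $E,E'$ with invariants $j,j'$ are related by a cyclic isogeny of degree $N$. It generates $\Hom(E,E')\cong\Z$, so $\delta(E,E')=N$. We conclude by Theorem~\ref{isog} and the inequality $h_+(E)\le c\max\{1,h(j)\}$.

In (b), fix a member $A$ of the class with height at most $H$, if there is one. By Theorem~\ref{isog}, every other such member is the quotient of $A$ by a subgroup of order at most $e^{cH}$. A subgroup of order $k$ is generated by $2g$ points of $A[k]$, so there are at most $k^{4g^2}$ of them.
\end{proof}

\begin{exmpl}\label{optimal}
Fix an elliptic curve $E$ over $\Qbar$ without complex multiplication. Let $f\colon E\to E_N$ be the quotient by a cyclic subgroup of order $N$. Then
\[
\delta(E,E_N)=N,\qquad h_F(E_N)\le h_F(E)+\tfrac12\log N .
\]
The two projectors, $f$ and its dual form a basis of $\End(E\times E_N)$, and so $\Delta(E\times E_N)=16N^2$. The heights in Theorems~\ref{disc} and~\ref{isog} therefore cannot be replaced by any function of them which grows less than linearly. For Theorem~\ref{isog} this shows it for $g=1$, and for Theorem~\ref{disc} for $g=2$. Taking products with a fixed abelian variety having no factor isogenous to $E$ gives the same conclusion in all higher dimensions.
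\end{exmpl}

\end{document}
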